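# The Broadhurst–Kreimer Conjecture to Leading Order in Every Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every depth $m$ the dimension of the depth-graded motivic multiple zeta values of weight $n$, modulo $\zeta(2)$, agrees with the Broadhurst–Kreimer prediction up to $O(n^{m-2})$. The prediction has order $n^{m-1}$ when $n\equiv m \pmod 2$, so this gives the exact asymptotics. The proof uses complexes of graphs with an involution, degenerations of Prym varieties, and the decomposition theorem at the cusp of the moduli space of abelian varieties.

## 1 Introduction

### 1.1 Main result and applications

The multiple zeta value
$$\zeta(k_1,\dots,k_m)=\sum_{0<n_1<\dots<n_m}n_1^{-k_1}\cdots n_m^{-k_m}$$
has weight $k_1+\dots+k_m$ and depth $m$. We count the motivic versions of these numbers when the depth is fixed and the weight is large.

Let $\mathcal Z$ be the algebra of motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$. It is dual to the enveloping algebra of the motivic Lie algebra $\mathfrak g$, which has generators $\sigma_3,\sigma_5,\dots$ [Br1]. Grading by depth gives spaces $\mathcal Z_{n,m}$ of weight $n$ and depth $m$. Their sum is dual to the enveloping algebra of $\mathfrak{dg}=\operatorname{gr}\mathfrak g$ [Br2]. The motivic form of the conjecture of Broadhurst and Kreimer [BK, Br2] is
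$$\sum\dim\mathcal Z_{n,m}\,s^nt^m=\frac1{1-\mathbb O\,t+\mathbb S\,t^2-\mathbb S\,t^4},\qquad \mathbb O=\frac{s^3}{1-s^2},\quad \mathbb S=\frac{s^{12}}{(1-s^4)(1-s^6)}.\tag{1}$$

Depths two and three are known by work of Zagier, Ihara–Takao and Goncharov; see [G2]. Goncharov compares depth $m$ with the cohomology of $GL_m(\mathbb Z)$ with coefficients in symmetric powers [G1, G2, G3], and Horozov [Ho] computed the groups that occur for $m=4$. That comparison uses the Voronoi decomposition one rank at a time. Our method applies to all ranks at once.

**Theorem 1.1.** *Fix $m\ge2$. Then $\dim\mathcal Z_{n,m}$ differs from the coefficient of $s^nt^m$ on the right of (1) by $O(n^{m-2})$. Explicitly, put $\alpha,\beta=(3\pm\sqrt3)/6$. For $n\equiv m\pmod 2$,*
$$\dim\mathcal Z_{n,m}=\sqrt3\,(\alpha^{m+1}-\beta^{m+1})\frac{(n/2)^{m-1}}{(m-1)!}+O(n^{m-2}),$$
$$\dim\mathfrak{dg}_{n,m}=(\alpha^m+\beta^m)\frac{(n/2)^{m-1}}{m!}+O(n^{m-2}).$$

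For $m=2,3$ the second formula gives the known leading terms $n/6$ and $n^2/48$. The next three are $7n^3/3456$, $11n^4/69120$ and $13n^5/1244160$.

The theorem comes from a description of $\mathfrak{dg}$. Its depth one elements satisfy quadratic relations indexed by even period polynomials of cusp forms. Let $\mathfrak a$ be the abstract Lie algebra with these generators and relations.

**Theorem 1.2.** *In each depth $m\ge2$, the kernel and the cokernel of $\mathfrak a\to\mathfrak{dg}$ have dimension $O(n^{m-2})$ in weight $n$.*

The period map turns Theorem 1.1 into an upper bound for real multiple zeta values. By the recent proof of the Deligne–Drinfeld conjecture [O, W2], both theorems also describe the depth-graded Grothendieck–Teichmüller Lie algebra.

We do not prove (1) exactly. In particular, the contribution of $\mathbb S\,t^4$ lies within our error term.

### 1.2 Methods and notation

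Our vector spaces carry a *rank* $m$ and a polynomial degree $d\ge0$. These become the depth $m$ and the weight $n=m+d$. A space $X=\bigoplus_dX_d$ of rank $m$ is *negligible* if

- $\dim X_d=O(d^{m-2})$, when $m\ge2$;
- $\dim X<\infty$, when $m=1$;
- $X=0$, when $m=0$.

It is *moderate* if it would be negligible in rank $m+1$. Ranks add under tensor products. The product of a moderate space and a negligible space is negligible. We write $S^d$ for the $d$-th symmetric power and $S^\bullet=\bigoplus_dS^d$.

We construct a differential graded algebra $\mathcal B$ of graphs with an involution, which maps onto the quadratic dual of $\mathfrak a$. We then prove two statements about it, both modulo negligible spaces.

1. The indecomposables of $\mathcal B$ have homology only in degree $2m-1$, and this homology is spanned by trees. Trees compute the Ihara bracket (Sections 3 and 4).
2. In rank $m\ge4$, the algebra $\mathcal B$ has no homology in degrees at most $2m-2$ (Sections 5 and 6).

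The second statement lets us lift linear forms on $\mathfrak a$ to $\mathcal B$. The first shows that they factor through $\mathfrak{dg}$.

The second statement is geometric. A family of $m$-dimensional abelian varieties with $e$ moduli gives vanishing in degrees at most $e-m$. Jacobians have $3m-3$ moduli, which is one too few. This is why we use Prym varieties, and hence graphs with an involution.

Several ideas are borrowed.

- The passage from planar trees to the dihedral Lie coalgebra and to modular symbols is Goncharov's [G1, G3].
- Enriquez and Lochak [EL] related (1) to Koszul duality. Koszul duality for Steinberg modules appears in [MNP], and its relation to polylogarithms in [CRR].
- Graph complexes compute weight zero cohomology of moduli spaces of curves [CGP, Bra].
- The contraction of a stem and the filtration by internal loops come from [LV, SW, W1]. For ordinary graphs they give a known vanishing theorem, which is Proposition 3.1(a) below.

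## 2 Complexes of double graphs

A *double graph* $G$ is a finite graph $\tilde G$ with an involution $\iota$ that maps no edge to itself and has connected quotient. Edges, vertices and valences of $G$ are those of the quotient. A vertex is *ordinary* if it has two preimages, and *dilated* if it has one. We call $G$ *balanced* if $\tilde G$ is disconnected. Its *genus* is
$$h=\#\{\text{edges}\}-\#\{\text{ordinary vertices}\}+1.$$
Put
$$H(G)=H_1(\tilde G,\mathbb Q),\qquad N(G)=(1-\iota)H_1(\tilde G,\mathbb Z),\qquad L(G)=\operatorname{Hom}(N(G),\mathbb Q).$$
The *rank* of $G$ is $\dim L(G)$. It equals $h$ if $G$ is balanced and $h-1$ otherwise. Taking the coefficient of a lift of an edge $e$ defines $x_e\in L(G)$ up to sign. We call $e$ a *zero edge* if $x_e=0$.

To contract an edge, collapse both of its lifts. We allow only contractions that preserve the genus. These are of two kinds:

- an edge between distinct vertices, at least one of which is ordinary;
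- an *odd loop*, that is, a loop at an ordinary vertex with connected preimage. Its vertex becomes dilated.

An allowed contraction is surjective on $H$, and it is bijective on $H$ unless the edge is an odd loop. It preserves $N$ and the remaining $x_e$. An edge that cannot be contracted supports a nonzero element of $N$, so the remaining $x_e$ do not span $L$.

For a class $\mathcal C$ of graphs and a functor $M$ for contractions and isomorphisms, put
$$C(\mathcal C,M)=\bigoplus_{G\in\mathcal C}\bigl(\det\mathbb Q^{\operatorname{Edges}(G)}\otimes M(G)\bigr)_{\operatorname{Aut}G}.$$
The degree is the number of edges. The differential is the alternating sum of the allowed contractions that stay in $\mathcal C$. When no coefficients are named they are $S^\bullet L$, and the complex is denoted by $\mathcal C$ as well.

We write $\mathcal C\ge b$ if $H_i(\mathcal C,H^{\otimes k}\otimes S^\bullet L)$ is negligible for all $k\ge0$ and all $i<b$.

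**Lemma 2.1.** *Let $G$ be built from graphs $G_j\in\mathcal C_j$ in such a way that $H(G)$ is, compatibly with $\iota$, an extension of a constant functor by $\bigoplus H(G_j)$. If $\mathcal C_j\ge b_j$, then the homology of $\prod\mathcal C_j$ with coefficients $H(G)^{\otimes k}\otimes S^\bullet L(G)$ is negligible in degrees below $\sum b_j$.*

*Proof.* The coefficients have a filtration whose associated graded is a finite sum of functors
$$\bigotimes_j\bigl(H(G_j)^{\otimes k_j}\otimes S^\bullet L(G_j)\bigr)\otimes S^\bullet\mathbb Q^a,\qquad a+\sum\dim L(G_j)=\dim L(G).$$
Apply the Künneth formula. $\square$

Let $\mathcal T_m$ be the class of graphs of rank $m$ with a chosen dilated vertex, the *base*, in which every ordinary vertex has valence at least three. The *blocks* of such a graph are the closures of the components of the complement of the base. Gluing at the base makes $\mathcal T=\bigoplus\mathcal T_m$ a commutative differential graded algebra. As an algebra it is free on the graphs with one block. We need the following complexes.

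- $\mathcal B\subset\mathcal T$ is the subalgebra of graphs without zero edges. It is again free.
- $\mathcal L_m$ is the quotient of $\mathcal T_m$ spanned by graphs with one block.
- $\mathcal L_m^+\subset\mathcal L_m$ is spanned by the graphs for which $\tilde G$ minus the base is disconnected, and $\mathcal L_m^-=\mathcal L_m/\mathcal L_m^+$.
- $\mathcal L'_m\subset\mathcal L_m$ is obtained by omitting the graphs of $\mathcal L_m^+$ whose base has valence one.
- $\mathcal L_m^{\rm tree}\subset\mathcal L'_m$ is spanned by the trees with ordinary inner vertices whose $m+1$ leaves are all glued to the base. For $m=1$ this is a single loop.

## 3 Homology of the indecomposable graphs

A *mark* on $G$ is a vertex of $\tilde G$. Let $\mathcal C^+_{h,r}$ and $\mathcal C^-_{h,r}$ be the classes of balanced and unbalanced graphs of genus $h$ with $r$ numbered marks. At each ordinary vertex we require that the valence plus the number of marks be at least three.

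**Proposition 3.1.** *For every $h\ge1$:*

*(a) $\mathcal C^+_{h,1}\ge2h-1$;  (b) $\mathcal C^-_{h,1}\ge2h-2$;  (c) $\mathcal L^-_h\ge2h$;  (d) $\mathcal T_h\ge2h$.*

We prove the four statements together, by induction on $h$. Statement (d) is trivial for $h=0$.

### 3.1 Forgetting a mark

Let $M$ be a functor on $\mathcal C^\pm_{h,r-1}$, where $2h+r-1\ge3$. A new mark can be put at a vertex of $\tilde G$ or inside an edge of $\tilde G$. It can also be put, together with an old mark, at the end of a new edge, either on the same sheet as that mark or on the opposite one. Hence
$$C(\mathcal C^\pm_{h,r},M)=C\bigl(\mathcal C^\pm_{h,r-1},\,M\otimes[\,C_1(\tilde G)\oplus\mathbb Q^{2r-2}\to C_0(\tilde G)\,]\bigr).\tag{2}$$

For $r\ge2$ the map in brackets is onto, and its kernel is an extension of a constant functor by $H$. So each further mark raises a bound by one. Starting from $\mathcal C^+_{0,3}$, whose graphs have no edges, we see that $\mathcal C^+_{0,r}$ has homology only in degree $r-3$. For those $h$ for which (a) and (b) hold, we get
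$$\mathcal C^+_{h,r}\ge2h+r-2,\qquad\mathcal C^-_{h,r}\ge2h+r-3.\tag{3}$$

Now let $r=1$ and $h\ge2$. Give an ordinary vertex the mass $\operatorname{val}-2$, shared equally by its two preimages, and give a dilated vertex the mass $\operatorname{val}$. This $0$-chain has total mass $2h-2\neq0$ and is compatible with contractions. It therefore splits the augmentation in (2), and $C(\mathcal C^\pm_{h,0},M)$ is a direct summand of $C(\mathcal C^\pm_{h,1},M)$.

### 3.2 Graphs with an ordinary base

Let $\mathcal O_h^\pm$ be the class of balanced, respectively unbalanced, graphs of genus $h$ with an *ordinary* base vertex and a chosen preimage of it. The base may have any positive valence. The other ordinary vertices have valence at least three. Contractions that would dilate the base are omitted. If the base has valence one, we call its edge the *stem*.

The graphs whose stem ends at a dilated vertex form a subcomplex, which is $\mathcal T_{h-1}$ shifted by one. Contracting the stem is a bijection from the other graphs with a stem to the graphs without a stem. The quotient by the subcomplex is thus the cone of an isomorphism. So $\mathcal O^+_h$ is acyclic, and $\mathcal O^-_h\ge2h-1$ by (d) for $h-1$.

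Let $\mathcal K^\pm_h$ be the quotient of $\mathcal O^\pm_h$ spanned by graphs with one block. For a graph with $c$ blocks, the ordered partitions of the set of blocks span the multilinear part of the bar complex of a polynomial ring in $c$ variables. Its quotient by shuffles, the Harrison complex, is a direct summand and is exact for $c\ge2$.

It follows that $\mathcal K_h^\pm$ has a resolution whose term in position $j-1$ is a direct summand of
$$\bigoplus_{h_1+\dots+h_j=h}C(\mathcal O_{h_1}\times\dots\times\mathcal O_{h_j}).$$
Here $\mathcal O=\mathcal O^+\sqcup\mathcal O^-$, and the coefficients are pulled back by gluing at the base. Lemma 2.1 applies to this gluing. A term with a balanced factor is acyclic, and $\sum(2h_i-1)+j-1=2h-1$. Therefore
$$\mathcal K^+_h\ \text{is acyclic},\qquad\mathcal K^-_h\ge2h-1.\tag{4}$$

Let $\mathcal K'^\pm_h\subset\mathcal K^\pm_h$ be the subcomplex in which the base has valence $r\ge2$. For $h=1$ it is a single loop, in degree one. For $h\ge2$ we filter it by $r$; contracting an edge at the base increases $r$. Deleting the base identifies each graded piece with a direct summand of a sum of complexes $\mathcal C^\pm_{h',r}$, shifted by $r$, where $h'=h-r+1<h$. By (3) and Lemma 2.1 we obtain the following bounds.

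| graph left after deleting the base | bound |
|---|---|
| balanced, $h'=0$ | $2r-3=2h-1$ |
| balanced, $h'\ge1$ | $2h'+2r-2=2h$ |
| unbalanced | $2h'+2r-3=2h-1$ |

So $\mathcal K'^\pm_h\ge2h-1$. The quotient $\mathcal K^\pm_h/\mathcal K'^\pm_h$ is $\mathcal C^\pm_{h,1}$ shifted by one. The exact sequence
$$H_{i+1}(\mathcal K_h^\pm)\to H_i(\mathcal C^\pm_{h,1})\to H_i(\mathcal K'^\pm_h)$$
together with (4) proves (a) and (b).

### 3.3 Graphs with a dilated base

Filter $\mathcal L^-_h$ by the valence $r\ge1$ of the base. Number the edges at the base and choose their lifts. Each graded piece becomes a direct summand of a complex on $\mathcal C^-_{h',r}$, shifted by $r$, with $h'=h-r+1\le h$. The bound (3) gives only $2h-1$. We gain the missing degree from the coefficients.

The forms $u_1,\dots,u_r\in L$ of the edges at the base are linearly independent. The quotient $L_1=L/\langle u_2,\dots,u_r\rangle$ has dimension $h'$ and is a functor on $\mathcal C^-_{h',1}$. Filter $S^\bullet L$ by the powers of the ideal $(u_2,\dots,u_r)$, and forget the last $r-1$ marks by (2). Since $(2h'-1)+(r-1)+r=2h$, it is enough to prove that
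$$H_i(\mathcal C^-_{h',1},H^{\otimes k}\otimes S^\bullet L_1)\ \text{ is negligible in rank }h'\text{ for }i<2h'-1.\tag{5}$$

For $h'=1$ the only graphs are a dilated point and an odd loop. The contraction of the loop is onto on coefficients, so $H_0=0$.

Let $h'\ge2$, and now let $G$ denote the unmarked graph and $L=L(G)$. Then $L_1$ is an extension of $L\ne0$ by $\mathbb Qu_1$. As the mark moves, $S^dL_1$ forms a local system on $\tilde G$. Its monodromy along $\gamma\in H$ is $\exp(u_1\partial_{(1-\iota)\gamma})$. As in (2), the complex in (5) is
$$C\bigl(\mathcal C^-_{h',0},\,H^{\otimes k}\otimes C_*(\tilde G,S^dL_1)\bigr).$$

Filter $C_*(\tilde G,S^dL_1)$ by powers of $u_1$. The first differential of the spectral sequence consists of the maps
$$H\otimes S^aL\to S^{a-1}L,\qquad \gamma\otimes f\mapsto\partial_{(1-\iota)\gamma}f.$$
These are onto and are functorially split. Thus $H_0(\tilde G,S^dL_1)=S^dL$, which is negligible in rank $h'$. The functor $H_1(\tilde G,S^dL_1)$ is filtered by direct summands of $H\otimes S^aL$, one for each $a\le d$. By (b) and Section 3.1 we have $\mathcal C^-_{h',0}\ge2h'-2$. Summing over $a$ proves (5), and hence (c).

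Identifying the two preimages of the base shows that $\mathcal L_h^+$ is the complex of $\iota$-coinvariants of $\mathcal K_h^+$. It is acyclic by (4), so $\mathcal L_h\ge2h$. Filtering $\mathcal T_h$ by the number of blocks and applying Lemma 2.1 gives (d). This completes the induction. $\square$

**Corollary 3.2.** *The homology of $\mathcal L_m^{\rm tree}$ lies in degree $2m-1$. In degrees at most $2m-1$, its map to the homology of $\mathcal L'_m$ has negligible cokernel.*

*Proof.* The first claim is the computation of $\mathcal C^+_{0,m+1}$ in Section 3.1. The quotient $\mathcal L'_m/\mathcal L_m^{\rm tree}$ is filtered by $\mathcal L^-_m$ and by summands of the pieces in the second row of the table. All of these have the bound $2m$. $\square$

## 4 Trees and modular symbols

### 4.1 The Ihara bracket

For a tree with legs $u_0,\dots,u_m$, the space $L$ is spanned by the $u_i$ subject to $\sum u_i=0$. Orient a rooted planar binary tree by listing the root edge, then the left subtree, then the right subtree. Every subtree has an odd number of edges, so the orientation does not depend on which leg is the root.

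Let $c(u_0,\dots,u_m)$ be the sum of the planar trivalent trees with this cyclic order of legs. Let $\mathcal D_m\subset\mathcal B_m$ be the span of the chains $c(u_0,\dots,u_m)\otimes F$ with $F\in S^\bullet L$. The top homology of the complex of trees is dual to the space of Lie words, and Lie words embed in associative words. Hence $\mathcal D_m=H_{2m-1}(\mathcal L_m^{\rm tree})$.

In $\mathcal B$ the contractions of inner edges cancel in pairs. The contractions of legs give
$$\partial c(u_0,\dots,u_m)=\sum_{i\bmod m+1}\ \sum_{j=1}^{m-1}c(*,u_{i+1},\dots,u_{i+j})\cdot c(*,u_{i+j+1},\dots,u_{i+m}),$$
where $*$ is minus the sum of the other entries. So $\mathcal D$ is a Lie coalgebra, and its cochain algebra $\Lambda\mathcal D$ is a subalgebra of $\mathcal B$.

An element $f$ of the graded dual $\mathcal D_m^*$ is determined by the translation invariant polynomial
$$f(y_0,\dots,y_m)=\bigl\langle f,\ c(u_0,\dots,u_m)\otimes\exp\textstyle\sum y_iu_i\bigr\rangle .$$
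We have $\sum_a y_au_a=\sum_a(y_a-y_i)u_a$ for every $i$. So the bracket of $f\in\mathcal D_j^*$ and $f'\in\mathcal D_{m-j}^*$ is
$$\sum_{i\bmod m+1}f(y_i,y_{i+1},\dots,y_{i+j})\,f'(y_i,y_{i+j+1},\dots,y_{i+m})-(f\leftrightarrow f').$$
Up to an overall sign, this is the Ihara bracket in the polynomial representation of [Br2, §6].

The space $\mathcal D_1^*$ consists of the even polynomials in $y_1-y_0$. Those without constant term therefore generate a copy of the subalgebra $\mathfrak q\subset\mathfrak{dg}$ generated in depth one. The constant commutes with them.

We use the following results in low depth [G2, Theorems 2.4 and 2.6]. For even $n$ we have $\dim\mathfrak q_{n,2}=\lfloor(n-2)/6\rfloor$. Moreover, with subscripts denoting depth, the sequence
$$0\to\Lambda^3\mathfrak q_1\to\mathfrak q_1\otimes\mathfrak q_2\to\mathfrak q_3\to0\tag{6}$$
is exact. The space $\mathcal D^*_2$ consists of the alternating translation invariant polynomials of even degree in three variables. A dimension count then gives $\mathcal D_2^*=\mathfrak q_2$.

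### 4.2 Symbols

Following Lee and Szczarba [LS], consider alternating symbols $[x_1,\dots,x_i]$ of lines in $\mathbb Q^m$. A symbol is zero if its lines do not span, and the differential omits a line. Tensor this complex with $S^\bullet\mathbb Q^m$ and take $GL_m(\mathbb Z)$-coinvariants. Call the result $\mathcal S_m$.

Direct sum makes $\mathcal S=\bigoplus\mathcal S_m$ a commutative differential graded algebra, which is free as an algebra. To see this, consider the decompositions of the lattice in which every line of a given symbol lies in a summand. Their projectors commute, so there is a unique finest one.

Give $L(G)$ the lattice dual to $N(G)$. By Section 2, the rule $G\mapsto[x_e]_{e\in\operatorname{Edges}(G)}$ defines a homomorphism $\mathcal B\to\mathcal S$. We write $Q$ for indecomposables.

**Lemma 4.1.** *The map $Q\mathcal B\to Q\mathcal S$ factors through the inclusion $Q\mathcal B\subset\mathcal L'$.*

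*Proof.* Send every graph with a zero edge to $0$. To check that this is a chain map, we need only treat a graph $G\in\mathcal L'$ with exactly one zero edge $e$, and show that the symbol of $G/e$ is decomposable.

Deleting $e$ does not change $N\otimes\mathbb Q$. By the formula for the rank, $e$ is a bridge that separates a balanced graph $G_2$ from a graph $G_1$ containing the base. The valence condition shows that $G_2$ has positive genus. The graph $G_1$ has an edge, since otherwise $G$ would have been omitted from $\mathcal L'$. Thus $N(G/e)=N(G_1)\oplus N(G_2)$ is a nontrivial decomposition, and it splits the symbol. $\square$

Let $A$ be the quotient of $\mathcal S$ by all ranks $m\ge3$ and, in rank two, by the symbols with at least three lines and their boundaries. Its differential is zero. Manin's presentation of modular symbols by unimodular ones [Ma] gives
$$A=\mathbb Q\oplus A_1\oplus A_2,\qquad A_1=\mathcal D_1,\qquad A_2=\Lambda^2\mathcal D_1/\partial\mathcal D_2.\tag{7}$$
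So $A_2^*$ is the space of quadratic relations in $\mathcal D^*$. The Lie algebra with generators $A_1^*$ and relations $A_2^*$ is $\hat{\mathfrak a}=\mathfrak a\oplus\mathbb Q$, where the central summand is the constant polynomial.

## 5 Boundary cohomology of families of abelian varieties

Let $\mathcal A_m$ be the moduli stack of principally polarized abelian varieties. Let $\mathcal A_m^*$ be its minimal compactification, and let $\infty$ be the zero-dimensional cusp.

Let $\bar Y$ be a connected smooth proper Deligne–Mumford stack over $\bar{\mathbb Q}$ with projective coarse space. Let $D$ be a normal crossing divisor and put $Y=\bar Y-D$. Let $P\to\bar Y$ be a semiabelian scheme of relative dimension $m\ge2$ which is a principally polarized abelian scheme over $Y$. Assume that $P$ has toric rank one at the generic points of $D$.

By [FC] we get a map $\pi:\bar Y\to\mathcal A_m^*$ and a proper map $p:Y\to\mathcal A_m$. The fibre $F=\pi^{-1}(\infty)$ is the union of the strata of $D$ over which $P$ is a torus. On such a stratum $S$, let $L$ be the rational cocharacter group of the torus. It has finite monodromy. Each branch $b$ of $D$ along $S$ has a vanishing cycle $x_b\in L$, and its monodromy logarithm $N_b$ is a nonzero multiple of $x_b\langle x_b,\cdot\rangle$. The $x_b$ span $L$.

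Define a complex by
$$C_i(Y)=\bigoplus_{S\subset F,\ \operatorname{codim}S=i}H_0\bigl(S,\det(\text{branches})\otimes S^\bullet L\bigr).$$
Its differential omits a branch.

**Theorem 5.1.** *Let $e=\dim p(Y)$. Then $H_i(C(Y))$ is negligible for $i\le e-m$.*

We use $\ell$-adic sheaves. All the objects below are defined over a number field. Weights refer to a Frobenius element at a prime of good reduction for the finitely many varieties that occur, and these varieties do not depend on $d$. Taking the part of weight zero is exact, and we denote it by a superscript $0$.

Let $X$ be the base change of $\mathcal A_m$ to the strict henselization of $\mathcal A_m^*$ at $\infty$. For a complex $K$ on $X$ put $\Psi_i(K)=H^{-i}(X,K)$. This is the stalk at $\infty$ of the direct image of $K$. Let $\omega_Y$ be the dualizing complex of $Y$, and put $\Omega=Rp_*\omega_Y$.

On a toroidal compactification, the universal semiabelian scheme is a torus over the fibre above $\infty$. The torsion of this torus extends to the henselization by proper base change. So the rational Tate module $\mathbb H$ on $X$ lies in an exact sequence
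$$0\to L(1)\to\mathbb H\to L^*\to0.$$
For $d\ge m$ put
$$M=S^dL,\qquad\mathbb V=S^{d-m}\mathbb H\otimes\det L^*\,(-d).$$
The relative de Rham resolution
$$0\to M(d)\to S^d\mathbb H\to S^{d-1}\mathbb H\otimes L^*\to\dots\to S^{d-m}\mathbb H\otimes\Lambda^mL^*\to0$$
defines a morphism $\eta:\mathbb V\to M[m]$.

The decomposition theorem applies to $\mathbb V$ but not to $M$. We use $\eta$ to transfer its conclusion.

### 5.1 The coefficients $M$

Filter $F$ by strata. For $\mathcal F=M$ or $\mathbb V$ we get a spectral sequence
$$E^1_{c,q}=\bigoplus_{S\subset F,\ \operatorname{codim}S=c}H_q\bigl(T_S,\det(\text{branches})\otimes\mathcal F\bigr)\ \Rightarrow\ \Psi_{c+q}(\Omega\otimes\mathcal F).\tag{8}$$
Here $T_S$ is the punctured tubular neighbourhood of $S$. Its homology is computed from $H_*(S,H_*(I_S,\cdot))$, where $I_S=\mathbb Z_\ell(1)^c$ is the inertia group.

The homology of $I_S$, and that of any finite étale cover of $S$, has negative weights in positive degrees. The sheaf $M$ has finite monodromy along $S$ and is unramified along $D$. Hence $\Psi_*(\Omega\otimes M)$ has weights at most zero, and
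$$\Psi_i(\Omega\otimes M)^0=H_i(C(Y))_d\otimes\mathbb Q_\ell.\tag{9}$$
The bound on weights does not use the assumption on the toric rank along $D$.

### 5.2 The coefficients $\mathbb V$

**Lemma 5.2.** *The map $\eta:\Psi_{i+m}(\Omega\otimes\mathbb V)^0\to\Psi_i(\Omega\otimes M)^0$ has negligible kernel and cokernel.*

*Proof.* It suffices to prove this on the first page of (8). We may replace each $S$ by a finite Galois cover on which $L$ and the branches are constant.

Choose branches whose vanishing cycles $x_1,\dots,x_m$ form a basis of $L$, and let $I'\subset I_S$ be their inertia group. Complete this basis to a symplectic basis $x_j,\xi_j$ of $\mathbb H$. As an $I'$-module,
$$\mathbb V=\bigoplus_{a_1+\dots+a_m=d-m}\ \bigotimes_jS^{a_j}\langle x_j,\xi_j\rangle(-a_j-1).$$
The $j$-th factor has a one-dimensional $H_1$ of weight zero, spanned by $x_j^{a_j}$. It has a one-dimensional $H_0$ of weight $2a_j+2$, spanned by $\xi_j^{a_j}$.

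The passage from $I'$ to $T_S$ tensors the graded pieces with $H_*(I_S/I')\otimes H_*(S)$. This space does not depend on $d$, and it has weight zero only in degree zero. So a class involving an $H_0$-factor can contribute to weight zero only when the corresponding $a_j$ is bounded. Such classes span a negligible space.

The remaining classes are the monomials $\prod x_j^{a_j}$ in degree $m$. The de Rham resolution is the tensor product of the resolutions for the $m$ factors, so $\eta$ sends this monomial to a nonzero multiple of $\prod x_j^{a_j+1}$. These images are independent and span a subspace of negligible codimension in $S^dL$. $\square$

### 5.3 The perverse filtration

Put $K={}^p\tau_{\le-e}\Omega$ and $K'={}^p\tau_{>-e}\Omega$. By the decomposition theorem [BBD], the triangle $K\to\Omega\to K'$ splits over $\bar{\mathbb Q}$. We shall not need the splitting to be Galois equivariant.

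**Lemma 5.3.** $\Psi_*(K'\otimes M)^0=0$.

*Proof.* Over a dense open subset of $p(Y)$, the cohomology sheaves of $\Omega$ are lisse and lie in degrees at most $-2e$. Hence $K'$ vanishes there. Let $Y'\subsetneq Y$ be the preimage of the support of $K'$, and put $\nu=\dim Y$. The split surjection $\Omega\to K'$ factors through $Rp_*\mathbb Q_{\ell,Y'}(\nu)[2\nu]$.

It is therefore enough to show that $\Psi_*(Rp_*\mathbb Q_{\ell,Z}\otimes M)$ has weights at most $2\dim Z$ for every $Z$ proper over $Y$. For smooth $Z$ this is the bound of Section 5.1, applied to a normal crossing compactification of $Z$. In general, take a smooth proper alteration of $Z$. Over a dense open set, the constant sheaf is a direct summand of the direct image from the alteration. The complement and its preimage are handled by induction on dimension. $\square$

**Lemma 5.4.** *The space $\Psi_i(K\otimes\mathbb V)^0$ is negligible for $i\le e$.*

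*Proof.* The quadratic character $\det L$ is defined over an étale neighbourhood of $\infty$. We work over this neighbourhood, where $\mathbb V$ is a semisimple local system of geometric origin. Let $j:Y\to\bar Y$ be the inclusion. Let $\mathcal I$ be the intersection complex on $\bar Y$, shifted and twisted so that it extends $\omega_Y\otimes\mathbb V$.

Along a stratum, the stalk of $Rj_*\mathbb V$ is computed by the Koszul complex of the $N_b$, with one copy of $\mathbb V$ for each set $J$ of branches. The stalk of the intersection complex is computed by the subcomplex with terms $(\prod_{b\in J}N_b)\mathbb V$ [CKS, §1].

A nonzero differential operator with constant coefficients is surjective on polynomials. Hence $(\prod_{b\in J}N_b)\mathbb V$ consists of all the multiples of $\prod_{b\in J}x_b$. Along $F$ the graded pieces of $\mathbb V$ are, up to a twist, $S^{d-m-a}L\otimes S^aL^*$, of weight $2m+2a$. So the part of bounded weight in the quotient by $\prod_{b\in J} x_b$ has dimension $O(d^{m-2})$. Filtering $F$ by strata, we conclude that
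$$H^{-i}(R\pi_*\mathcal I)_\infty\to\Psi_i(\Omega\otimes\mathbb V)\tag{10}$$
has negligible cokernel in weight zero.

By the decomposition theorem, $\mathcal P={}^p\tau_{\le-e}R\pi_*\mathcal I$ is a direct summand of $R\pi_*\mathcal I$. Over the open part it is the direct image of $K\otimes\mathbb V$ on the coarse space. Therefore the cokernel of
$$H^{-i}(\mathcal P)_\infty\to\Psi_i(K\otimes\mathbb V)\tag{11}$$
injects into the cokernel of (10). This injection is canonical, so it preserves weights.

The complex $\mathcal P$ is a sum of shifts $P_\alpha[s]$ with $s\ge e$, where the $P_\alpha$ are simple perverse sheaves. Unless $P_\alpha$ is supported at $\infty$, its stalk there lies in degrees at most $-1$. So for $i\le e$ only summands supported at $\infty$ contribute to the left side of (11). These vanish on the open part, and hence (11) is zero. $\square$

*Proof of Theorem 5.1.* By (9) and Lemma 5.3, the space in question is $\Psi_i(K\otimes M)^0$. Since $K$ is a direct summand of $\Omega$, the cokernel of $\eta$ for $K$ injects canonically into the cokernel of $\eta$ for $\Omega$. By Lemma 5.2, the map
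$$\Psi_{i+m}(K\otimes\mathbb V)^0\to\Psi_i(K\otimes M)^0$$
therefore has negligible cokernel. By Lemma 5.4, its source is negligible when $i+m\le e$. $\square$

## 6 Boundary cohomology of the Prym family

**Theorem 6.1.** *For $m\ge4$ and $i\le2m-2$, the space $H_i(\mathcal B_m)$ is negligible.*

*Proof.* Let $\bar Y$ be the stack of admissible double covers $\tilde C\to C$ of curves of genus $m$ with two marked branch points. It is smooth, proper and connected, and its boundary has normal crossings [ACV].

Let $P$ be the identity component of the kernel of $1+\iota$ on the generalized Jacobian of $\tilde C$. Over smooth curves this is the Prym variety, which is principally polarized of dimension $m$. The Prym map is dominant for $m=4$ [FNS, Proposition 1.2], and it is generically finite onto its image for $m\ge5$ [MP, §2.1]. Hence $e=10$ for $m=4$ and $e=3m-1$ for $m\ge5$. In both cases $e-m\ge2m-2$.

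Let $\tilde G$ be the dual graph of $\tilde C$. The rational character group of the toric part of $P$ is the anti-invariant part of $H_1(\tilde G,\mathbb Q)$. The Picard–Lefschetz formula gives the monodromy on the Prym part; compare [CGHL]. It is trivial at a ramified node. At an unramified node its logarithm is a nonzero multiple of the square of the form $x$ of the corresponding edge.

Let $D$ be the union of the boundary divisors with nontrivial monodromy. The hypotheses of Section 5 then hold, and it remains to identify $C(Y)$ with $\mathcal B_m$.

At a generic point of a stratum of $D$, all nodes are unramified and none is a zero edge. So the two branch points lie on the same component of $C$. The stratum lies in $F$ exactly when every component of the normalization has a Prym variety of dimension zero. This leaves three kinds of component:

- a rational curve with trivial cover, which is an ordinary vertex;
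- a curve of genus one with a connected étale cover, which is a dilated vertex;
- a rational curve containing the two branch points, which is the base.

The dual graphs are therefore exactly the graphs of $\mathcal B_m$.

For each kind of component, the moduli space with the preimages of the nodes labelled is connected. In the second case this is the connectedness of $Y_1(2)$. So each graph $G$ gives one stratum, and the monodromy of that stratum acts through all of $\operatorname{Aut}G$. Smoothing a node contracts its edge, and we stay in $F$ exactly when the contraction is allowed. Thus $C(Y)=\mathcal B_m$, and Theorem 5.1 applies. $\square$

## 7 The depth-graded motivic Lie algebra

Give a chain of rank $m$ and degree $i$ the *cohomological degree* $2m-i$. Then $\mathcal D$ and $A_1$ have degree one, and $A_2$ has degree two.

We write $\operatorname{Har}$ for Harrison homology, graded so that $\operatorname{Har}(B)=H(QB)$ when $B$ is free as an algebra. In characteristic zero, the homology of the bar complex is the free graded commutative algebra on the shifted Harrison homology. By (7), $\operatorname{Har}(A)$ lies in degrees at least one, and its part of degree one is $\hat{\mathfrak a}^*$.

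**Proposition 7.1.** *The map $\mathcal D=\operatorname{Har}(\Lambda\mathcal D)\to\operatorname{Har}(A)$ has negligible cokernel in every rank.*

*Proof.* Let $\mathcal B'\subset\mathcal B$ be the differential graded subalgebra that equals $\Lambda\mathcal D$ in ranks at most three and $\mathcal B$ in higher ranks. Let $I$ be the kernel of the surjection $\mathcal B'\to A$.

The cohomology $H^j(I)$ is negligible for $j\ge2$. In ranks one and two this follows from (7). In rank three it follows from (6), since the terms involving the constant polynomial are negligible. In higher ranks it is Theorem 6.1.

Now work in the quotient of the category of moderate spaces by the negligible ones. This is a semisimple abelian tensor category, the quotient functor is exact, and $H^{\ge2}(I)=0$ in it. We construct there an $A_\infty$-section $(s_k)$ of $\mathcal B'\to A$.

The vanishing of $H^2(I)$ and $H^3(I)$ gives a linear section $s_1$ with values in cocycles. For $k\ge2$ we need a map $s_k:(A_1\oplus A_2)^{\otimes k}\to I$ of degree $1-k$ such that
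$$\partial s_k=\sum_{a+b=k}\pm\, s_a\cdot s_b+\sum\pm\, s_{k-1}(1\otimes\dots\otimes\mu\otimes\dots\otimes1),$$
where $\mu$ is the product of $A$. Once the earlier $s_j$ have been chosen, the right side takes values in cocycles of $I$ of degree at least $k+(2-k)=2$. So $s_k$ exists.

It follows that the map on bar homology has negligible cokernel. The same is then true of its quotient $\operatorname{Har}(\mathcal B')\to\operatorname{Har}(A)$. The algebras $\mathcal B$ and $\mathcal S$ are free, so by Lemma 4.1 this last map factors as
$$\operatorname{Har}(\mathcal B')\to H(Q\mathcal B)\to H(\mathcal L')\to H(Q\mathcal S)\to\operatorname{Har}(A).$$
Only chains with at most $2m-1$ edges can contribute to $\operatorname{Har}(A)$. In these degrees, Corollary 3.2 says that $H(\mathcal L')$ is spanned by $\mathcal D$ modulo a negligible space. $\square$

*Proof of Theorem 1.2.* In degree one, the map of Proposition 7.1 is dual to the Lie homomorphism $\hat{\mathfrak a}\to\mathcal D^*$ that is the identity on generators. So this homomorphism has negligible kernel. By Section 4.1, the kernel of $\mathfrak a\to\mathfrak q\subset\mathfrak{dg}$ is negligible.

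For the cokernel, note that $\mathfrak{dg}$ is moderate, because its depth $m$ part embeds in the polynomials in $m$ variables. Fix $m\ge2$. The elements of $\Lambda^2\mathfrak g$ of weight $n$ and total depth at least $m$ form a subspace of codimension $O(n^{m-2})$. The bracket $\Lambda^2\mathfrak g\to\mathfrak g$ has cokernel of dimension at most one in each weight.

So the brackets of total depth at least $m$ have codimension $O(n^{m-2})$ in the weight $n$ part of $\mathfrak g$. Therefore $\mathfrak{dg}/[\mathfrak{dg},\mathfrak{dg}]$ is negligible in depth $m$. By induction on $m$, so is $\mathfrak{dg}/\mathfrak q$. $\square$

*Proof of Theorem 1.1.* By Proposition 7.1, $\operatorname{Har}(A)$ is negligible outside degree one. So, modulo negligible spaces, the bar homology of $A$ is the dual of $U\hat{\mathfrak a}$. The Euler characteristic of the bar complex is $1/(1-A_1(s)t+A_2(s)t^2)$, where $A_j(s)$ is the weight series of $A_j$.

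We have $A_1(s)=s+\mathbb O$. In even weight $n\ge4$, the space $A_2$ has dimension $\lfloor n/4\rfloor-\lfloor(n-2)/6\rfloor$, which is one more than the coefficient of $s^n$ in $\mathbb S$. The differences $A_1(s)-\mathbb O$ and $A_2(s)-\mathbb S$ are negligible in ranks one and two, and $\mathbb S$ is negligible in rank four. Theorem 1.2 and the Poincaré–Birkhoff–Witt theorem now give the first assertion.

To obtain the leading terms, we may replace $\mathbb O$ by $z=s/(1-s^2)$ and $\mathbb S$ by $z^2/6$. The denominator of (1) then becomes $(1-\alpha zt)(1-\beta zt)$. Expanding its inverse gives the formula for $\mathcal Z_{n,m}$. The logarithm of the Hilbert series of $U\mathfrak{dg}$ differs negligibly from the Hilbert series of $\mathfrak{dg}$, and expanding it gives the formula for $\mathfrak{dg}_{n,m}$. $\square$
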